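\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem*}{Remark}
\newtheorem*{grem}{General remarks}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
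\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Search bounds for conic bundles and norm forms]
{Polynomial search bounds for conic bundles\\ and norm form equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conic bundle over $\QQ$ with rational degenerate fibres
has a soluble smooth fibre of polynomially bounded height. In terms of the
discriminant, the exponent is independent of the number of degenerate fibres.
We also obtain a polynomial search bound for the equation $N_K(x)=P(t)$,
where $K$ is any number field and $P$ is any product of linear factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $r\geq3$ and let $f_i(u,v)=a_iu+b_iv$, for $1\leq i\leq r$, be pairwise
non-proportional linear forms with integer coefficients. Put
$\be_j=(-b_j,a_j)$, so that $\Delta_{ij}=f_i(\be_j)$ is, up to sign, the
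resultant of $f_i$ and $f_j$. For a number field $K$ we write $N_K$ for the
norm to $\QQ$ and $D_K$ for the absolute value of the discriminant. Local and
global norms are always understood to be non-zero. Given number fields
$K_1,\dots,K_r$ and $\lambda_1,\dots,\lambda_r\in\QQ^*$, consider the system
\begin{equation}\label{eq:system}
0\neq f_i(\bu)=\lambda_iN_{K_i}(x_i),\qquad(1\leq i\leq r),
\end{equation}
in the unknowns $\bu=(u,v)\in\QQ^2$ and $x_i\in K_i$. The Hasse principle and
weak approximation for \eqref{eq:system} were established by Browning,
Matthiesen and Skorobogatov \cite{BMS} for quadratic fields and by Browning and
Matthiesen \cite{BM} in general. A square-free refinement \cite{M} underlies
the fibration theorem of Harpaz and Wittenberg \cite{HW}; see \cite{HSW,AW}
for an approach through primes. In all these papers the fields and the forms
are fixed, and the size of the resulting points is not bounded in terms of them.

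We are concerned with the corresponding problem of \emph{search bounds}, in the
sense of Masser \cite{Masser}. Bounds that are polynomial in the coefficients
are known for quadratic forms \cite{Cassels} and for cubic forms in many
variables \cite{BDE}. No such bound appears to be known for conic bundles with
many degenerate fibres. One difficulty is that the system $(f_1,\dots,f_r)$ has
complexity $r-2$. For linear equations in primes, polynomial uniformity in the
coefficients is classical in the ternary case \cite{LT}. In higher complexity,
the results we are aware of allow coefficients as large as a power of the
logarithm of the variables \cite{Bi}, or polynomially large moduli outside an
exceptional set \cite{ST}.

Our first result is an analogue of Linnik's theorem for conic bundles. Let
$\bQ=(q_{jk})$ be a symmetric $3\times3$ matrix of forms in $\ZZ[u,v]$, where
$q_{jk}$ vanishes or has degree $d_0+d_j+d_k$ for some integers $d_0,\dots,d_3$.
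Then $\bx^T\bQ(u,v)\bx=0$ defines a conic bundle over $\mathbb P^1_\QQ$.

\begin{theorem}\label{t:conic}
Suppose that $\det\bQ=f_1\cdots f_r$, and let $\Delta$ be the least common
multiple of the $\Delta_{ij}$ with $i\neq j$. Then there is $\bu\in\ZZ^2$ with
$$0<|f_i(\bu)|\ll_r\Delta^{3200},\qquad(1\leq i\leq r),$$
such that the smooth conic $\bx^T\bQ(\bu)\bx=0$ has a rational point.
\end{theorem}

\begin{rem*}
The square of $\Delta$ divides the discriminant of $\det\bQ$. Together with
\cite{Cassels}, the theorem yields a rational point of polynomial height away
from the degenerate fibres. We have not optimised the exponent. It cannot be
smaller than $1$: if $r$ is even and $p\equiv3\pmod4$ is prime, then every
soluble smooth fibre of $x^2+y^2=p\prod_{i\leq r}(u-iv)z^2$ has height $\gg_rp$.
\end{rem*}

The second result concerns the norm form equations of \cite{BM}, and systems
of them. The fields are arbitrary and repeated roots are allowed.

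\begin{theorem}\label{t:norm}
Let $K_1,\dots,K_s$ be number fields, and let $P_1,\dots,P_s\in\ZZ[t]$ be
non-zero polynomials all of whose roots are rational. Let $H\geq2$ bound the
$D_{K_j}$ and the absolute values of the coefficients of the $P_j$. If the system
$$0\neq N_{K_j}(x_j)=P_j(t),\qquad(1\leq j\leq s),$$
has a solution with $t\in\QQ$ and $x_j\in K_j$, then it has one in which $t$
has height at most $H^C$. Here $C$ depends only on $s$ and on the degrees of
the fields and the polynomials.
\end{theorem}

Both theorems will be deduced in Section \ref{s:local} from a quantitative form
of weak approximation for \eqref{eq:system}. We call a positive integer $\Delta$
a \emph{modulus} for \eqref{eq:system} if it is divisible by every $D_{K_i}$ and
every $\Delta_{ij}$ with $i\neq j$, and if each $\lambda_i$ is a local norm from
$K_i$ at all primes $p\nmid\Delta$.

\begin{theorem}\label{t:WA}
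Suppose that the degrees of the $K_i$ divide $n$, and let $\Delta$ be a modulus
for \eqref{eq:system} that is divisible by $r!$. Let $\bu_0\in\ZZ^2$ and
$\bu_\infty\in\RR^2$. Assume, for all $i$ and all $p\mid\Delta$, that
$f_i(\bu_0)/\lambda_i$ is a local norm from $K_i$ at $p$, that
$f_i(\bu_\infty)/\lambda_i$ is a local norm from $K_i$ at the real place, and that
$$v_p(f_i(\bu_0))\leq v_p(\Delta),\qquad
\Delta^{-1}\leq|f_i(\bu_\infty)|\leq\Delta.$$
Then there are $\bu\in\ZZ^2$ and $T>0$ such that, for all $i$,
\begin{enumerate}
\item $\bu\equiv\bu_0\pmod\Delta$ and $|f_i(\bu)/f_i(T\bu_\infty)-1|<1/\Delta$;
\item $f_i(\bu)/\lambda_i$ is a norm from $K_i$, and $p^2\mid f_i(\bu)$ only if
$p\mid\Delta$;
\item $|f_i(\bu)|\ll_{r,n}\Delta^{200n}$.
\end{enumerate}
\end{theorem}

Theorem \ref{t:WA} rests in turn on an estimate for norms in a single
progression of large modulus. We write $[X]=\{1,\dots,X\}$ and use $\EE$ for
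averages.

\begin{definition}
Let $K$ be a number field of degree $n$ and put $c=1/(10n)$. Let $X,W,A$ be
positive integers and $\lambda\in\QQ^*$. We call $(K,X,W,A,\lambda)$
\emph{admissible} if
\begin{enumerate}
\item[(a)] $W\leq X^c$, $\;WX\leq A\leq X^{1+c}$ and $\gcd(A,W)=1$;
\item[(b)] $W$ is divisible by $D_K$, by $n^2\prod_{p\mid W}p$, and by every
prime $p\leq\log\log X$;
\item[(c)] $A/\lambda$ is a local norm from $K$ at the real place and at all
$p\mid W$, while $\lambda$ is a local norm from $K$ at all $p\nmid W$.
\end{enumerate}
\end{definition}

Fix a smooth function $\chi:\RR\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$,
and let $c_\chi=\int_0^\infty\chi'(x)^2\,dx$. For $\gamma>0$ put $R=X^\gamma$
and define the sieve weight
\begin{equation}\label{eq:nu}
\nu(a)=\frac{\phi(W)\log R}{c_\chi W}
\bigg(\sum_{d\mid a,\ \gcd(d,W)=1}\mu(d)\chi\Big(\frac{\log d}{\log R}\Big)\bigg)^2.
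\end{equation}
We use the terminology of \cite{GT-poly} for nilmanifolds.

\begin{theorem}\label{t:nil}
Let $n\geq1$ and $0<\eta<1$, and let $\gamma>0$ be sufficiently small in terms
of $n$ and $\eta$. For every admissible $(K,X,W,A,\lambda)$ with $[K:\QQ]=n$
there is a function $\theta:[X]\to\RR_{\geq0}$ such that
\begin{enumerate}
\item $\theta(m)=0$ unless $A+Wm$ is square-free and $(A+Wm)/\lambda$ is a norm
from $K$;
\item $\theta(m)\ll_{n,\gamma}\nu(A+Wm)$;
\item $\EE_{m\in[X]}\theta(m)\geq1-\eta-o(1)$;
\item for every filtered nilmanifold $G/\Gamma$, every Lipschitz function
$F:G/\Gamma\to[0,1]$ and every $g\in\mathrm{poly}(\ZZ,G_\bullet)$ we have
$$\EE_{m\in[X]}\theta(m)F(g(m)\Gamma)\leq\EE_{m\in[X]}F(g(m)\Gamma)+o(1).$$
\end{enumerate}
The terms $o(1)$ tend to zero as $X\to\infty$ at a rate that depends only on
$n,\eta,\gamma$ and, in \textup{(4)}, on the filtered nilmanifold and a bound for
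$\|F\|_{\mathrm{Lip}}$.
\end{theorem}

The essential point is that $c$ does not depend on the nilmanifold. This is
why the exponent in Theorem \ref{t:WA} does not depend on $r$.
Sections \ref{s:prog} and \ref{s:nil} contain the major and minor arc estimates
that are combined in Section \ref{s:proof} to prove Theorem \ref{t:nil}.
Theorem \ref{t:WA} is proved in Section \ref{s:WA}.

\begin{grem}
We work within the framework of Green and Tao \cite{GT-lin}. The technique of
expanding a correlation with norms as a sum over lattice points, and of studying
the composition of a nilsequence with the norm form, is due to Browning and
Matthiesen \cite{BM}. Its multiparameter form, with an average over sieve
moduli, is due to Matthiesen \cite[\S4]{M}. Those arguments lose a power of $W$
that grows with the degree of the nilsequence. We avoid this loss in Lemma
\ref{l:rigid} by differentiating along the norm one torus.

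We use the recent theorem of OpenAI \cite{OpenAI} that Landau--Siegel zeros do
not exist; see also the proof given by Banks \cite{Banks}. It enters only in Lemma
\ref{l:mertens}, and it is not needed for Theorems \ref{t:WA} and \ref{t:nil}
when the fields have no quadratic subfield.
\end{grem}

\section{Local solutions and the deduction of Theorems \ref{t:conic} and
\ref{t:norm}}\label{s:local}

In this section we assume Theorem \ref{t:WA}. The following facts about a field
$K$ of degree dividing $n$ will be used throughout the paper.
\begin{enumerate}
\item[(N1)] Every element of $1+n^2p\ZZ_p$ is an $n$th power, and hence a local norm.
\item[(N2)] If $p$ is unramified in $K$, then $a\in\QQ_p^*$ is a local norm if and
only if $v_p(a)$ is an integral combination of the residue degrees above $p$.
\item[(N3)] The knot group of $K$, that is, the group of rationals that are
everywhere local norms modulo $N_K(K^*)$, has order $O_n(1)$.
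\end{enumerate}
For (N3), recall that the knot group is dual to a subgroup of
$H^2(\mathrm{Gal}(L/\QQ),\widehat T)$, where $L$ is the normal closure and $T$
is the norm one torus \cite[\S6.3]{PR}. Only finitely many such groups occur for
given $n$. We also record the identity
\begin{equation}\label{eq:cramer}
\Delta_{ij}\bu=f_i(\bu)\be_j-f_j(\bu)\be_i.
\end{equation}

\begin{proposition}\label{p:hasse}
Suppose that the degrees of the $K_i$ divide $n$, and let $\Delta$ be a modulus
for \eqref{eq:system}. If \eqref{eq:system} is soluble over $\RR$ and over every
$\QQ_p$, then it has a rational solution with $\bu\in\ZZ^2$ and
$|f_i(\bu)|\ll_{r,n}\Delta^{800n^2}$ for all $i$.
\end{proposition}

\begin{proof}
Let $p$ be a prime, and put $e=v_p(\Delta)$ and $k=2e+2v_p(n)+n$. We claim that
there is a local solution with $\bu\in\ZZ_p^2$ and $v_p(f_i(\bu))<k+n$ for all $i$.
After scaling a given solution by a power of $p^n$, we may assume that
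$\bu\in\ZZ_p^2\setminus p^n\ZZ_p^2$. By \eqref{eq:cramer}, all but at most one
of the $f_i(\bu)$ have valuation at most $n-1+e$. Suppose that
$v_p(f_1(\bu))\geq k+n$, say. Choose $a\in f_1(\bu)p^{n\ZZ}$ with
$k\leq v_p(a)<k+n$ and put
$$\bu'=\bu+\Delta_{12}^{-1}(a-f_1(\bu))\be_2.$$
Then $f_1(\bu')=a$, and $f_j(\bu')/f_j(\bu)\in1+n^2p\ZZ_p$ for $j\neq1$. The claim
follows from (N1).

Let $\Delta'=(n\,r!\,\Delta)^{4n}$. For $p\mid\Delta'$ we have
$k+n\leq v_p(\Delta')$, and we choose $\bu_0\in\ZZ^2$ close to the above local
solutions at these primes. A real solution lies in one of the open sectors cut
out by the lines $f_i=0$. This sector contains a vector
$\bu_\infty=\pm\be_j\pm\be_{j'}$, and $1\leq|f_i(\bu_\infty)|\leq2\Delta$ for
all $i$. Now apply Theorem \ref{t:WA} with the modulus $\Delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conic} assuming Theorem \ref{t:WA}]
Since $\det\bQ$ has a simple zero at $\be_i$, the matrix $\bQ(\be_i)$ has rank $2$.
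Let $K_i=\QQ(\sqrt{\alpha_i})$ be the field of definition of the two lines in
this fibre. If $p\nmid2\Delta$, then the zero remains simple modulo $p$, so the
rank is $2$ modulo $p$ and $p$ is unramified in $K_i$. Thus $D_{K_i}\mid8\Delta$.

The Brauer class of the generic fibre has residue $\alpha_i$ at $f_i=0$ and is
unramified elsewhere. By Faddeev's exact sequence, $\alpha_1\cdots\alpha_r$ is a
square and there is $\mathcal A\in\mathrm{Br}(\QQ)$ such that the smooth fibre
above $\bu$ has the class
\begin{equation}\label{eq:faddeev}
\mathcal A+\sum_{i=1}^r(\alpha_i,f_i(\bu)).
\end{equation}

By \cite[Theorem 1.1]{BMS}, rational points are Zariski dense on a conic bundle
whose degenerate fibres exist and are all rational. Hence there is a primitive
$\bu_0\in\ZZ^2$, of unknown size, whose fibre is smooth and soluble. Put
$\lambda_i=f_i(\bu_0)$. We claim that $\lambda_i$ is a local norm from $K_i$ at
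each $p\nmid2\Delta$. This is clear if $v_p(\lambda_i)$ is even. Otherwise
$\bu_0$ is proportional to $\be_i$ modulo $p$, and $\bQ(\bu_0)$ is equivalent over
$\ZZ_p$ to a diagonal form $\langle\epsilon_1,\epsilon_2,\epsilon_3\lambda_i\rangle$
with units $\epsilon_j$. As this form is isotropic, $-\epsilon_1\epsilon_2$ is a
square. So the two lines are rational modulo $p$, and $p$ splits completely in
$K_i$. This proves the claim.

Therefore $8\Delta$ is a modulus for \eqref{eq:system}, and this system has the
solution $\bu_0$. Proposition \ref{p:hasse} with $n=2$ gives a solution $\bu$ of
the required size. The class \eqref{eq:faddeev} is the same for $\bu$ as for
$\bu_0$, and so it vanishes.
\end{proof}

When repeated roots are present, the numbers $f_i(\bu_0)$ may fail to be local
norms at large primes, and these have to be exchanged for small ones. We use
Linnik's theorem for number fields, see \cite{Weiss} and \cite[Theorem 3.1]{TZ}:
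every narrow ray class modulo $\mathfrak m$ of a number field $E$ contains a
prime ideal of degree one and of norm at most $(2D_EN\mathfrak m)^C$, where $C$
depends only on $[E:\QQ]$.

\begin{proof}[Proof of Theorem \ref{t:norm} assuming Theorem \ref{t:WA}]
Implied constants may depend on $s$ and the degrees. Let $L$ be the normal
closure of $K_1\cdots K_s$ and $n=[L:\QQ]$, so that $D_L\leq H^{O(1)}$. Write
$$P_j(u/v)=c_j\prod_{i=1}^rf_i(u,v)^{m_{ij}},\qquad c_j,m_{ij}\in\ZZ,$$
with pairwise non-proportional primitive forms $f_i$ that include $u$, $v$ and
$u+v$. Put
$\Delta_0=nD_L\prod_j|c_j|\prod_{i<i'}|\Delta_{ii'}|\leq H^{O(1)}$.
Let $\bu_0$ be a primitive vector representing a solution $t$. We may assume
that $t\neq0,-1$, so that the numbers $\lambda_i=f_i(\bu_0)$ are non-zero.
A prime $p\nmid\Delta_0$ divides at most one of them. By (N2), each
$\lambda_i^{m_{ij}}$ is therefore a local norm from $K_j$ at $p$.

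Fix $i$. Call $a\in\QQ^*$ \emph{negligible} if $a^{m_{ij}}$ is a norm from $K_j$
for all $j$, and $a$ is a local norm from $L$ at the real place and at all
$p\mid\Delta_0$. We shall multiply $\lambda_i$ by negligible numbers in two steps.

Let $\mathcal B=\bigoplus_{p\nmid\Delta_0}\mathcal B_p$, where $\mathcal B_p$ is the
group of those $a\in\QQ_p^*$ for which $a^{m_{ij}}$ is a local norm from $K_j$
for all $j$, taken modulo local norms from $L$. By class field theory, every
element of $\mathcal B$ with trivial Artin symbol in
$\mathrm{Gal}(L/\QQ)^{\mathrm{ab}}$ is the image of some $a\in\QQ^*$ that is a local
norm from $L$ at the remaining places. Then $a^{m_{ij}}$ is everywhere a local
norm from $K_j$. By (N3), the negligible numbers thus map onto a subgroup of
$\mathcal B$ of some index $k=O(1)$. Among any $k$ elements of the quotient there
is a non-empty subfamily with sum zero. So we may first arrange that $\lambda_i$
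fails to be a local norm from $L$ at fewer than $k$ primes $p\nmid\Delta_0$.

Let $p$ be one of these primes, and let $E\subset L$ be the decomposition field
of a prime above $p$. It has a prime ideal $\fp$ of norm $p$. Choose $\fp'$, of
prime norm $p'\leq H^{O(1)}$, in the narrow ray class of $\fp$ modulo
$n^2\Delta_0$. Only $O(1)$ such choices are made as $i$ and $p$ vary. By
including the earlier ones in the modulus, we can ensure that all the $p'$ are
distinct. We have $p'/p=N_E(y)$ for some totally positive
$y\equiv1\pmod{n^2\Delta_0}$. The algebra $K_j\otimes E$ is a product of fields
$E'\supset K_j$ whose degrees over $E$ are the residue degrees of $p$ in $K_j$,
and $(p'/p)^{[E':E]}=N_{E'}(y)$ is a norm from $K_j$. It follows from (N1) and
(N2) that $(p'/p)^{v_p(\lambda_i)}$ is negligible. In the second step we
multiply $\lambda_i$ by the product of these numbers.

Having done this for every $i$, consider \eqref{eq:system} with the new
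$\lambda_i$ and with all fields equal to $L$. It has the modulus
$\Delta_0\prod p'\leq H^{O(1)}$. The vector $\bu_0$ gives a local solution at the
real place and at all $p\mid\Delta_0$. If $p\nmid\Delta_0$, then there is an $i$
such that all $\lambda_{i'}$ with $i'\neq i$ are local norms at $p$. In this case
$\be_i+z\be_{i'}$ gives a local solution for any $i'\neq i$ and any $z\in p\ZZ_p$
with $z\Delta_{ii'}\in\lambda_i\QQ_p^{*n}$. Proposition \ref{p:hasse} now gives
a solution with $0<|u|,|v|\leq H^{O(1)}$. Since we only multiplied by negligible
numbers, $P_j(u/v)/P_j(t)$ is a norm from $K_j$ for all $j$.
\end{proof}

\section{Norms in arithmetic progressions}\label{s:prog}

In Sections \ref{s:prog}--\ref{s:proof} we fix admissible data
$(K,X,W,A,\lambda)$ with $X$ large, write $N=N_K$ and $n=[K:\QQ]$, and allow all
implied constants to depend on $n$. This section expresses the norms in the
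progression $A+W[X]$ through lattice points and counts these points in
subprogressions.

Give $K_\RR=K\otimes\RR$ the norm $\|x\|=\max_\sigma|\sigma(x)|$, where $\sigma$ runs
over the complex embeddings, and the Haar measure for which $\cO_K$ has covolume
$D:=D_K^{1/2}\leq X^{c/2}$. Consider the convex cone
$$\cC=\{sx:s>0,\ \|x-1\|<1/2\},$$
and let $v_0\asymp1$ be the volume of $\{x\in\cC:N(x)\leq1\}$. For $x,b\in\cC$
each $\sigma(b/x)$ has argument less than $\pi/3$ in absolute value. Thus
\begin{equation}\label{eq:cone}
\|x\|^n\asymp N(x),\qquad\Tr(b/x)\asymp\|b\|/\|x\|.
\end{equation}
Let $\Tr(\cO_K)=t\ZZ$ with $t>0$, so that $t\mid n$, and put $Q=W/t$. By (b) we
have $v_p(Q)>v_p(t)$ for all $p\mid W$.

Let $\fb$ be an integral ideal with $N\fb\equiv A\pmod W$, and let
$x_0\in K_\RR$ satisfy $N(x_0)=N\fb$. To the pair $(\fb,x_0)$ we attach
$$\Lambda=x_0\fb^{-1},\qquad m(x)=\frac{N(x)-A}{W},\qquad
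\cX=\{x\in(x_0+Q\Lambda)\cap\cC:0<m(x)\leq X\}.$$
All estimates below are uniform in this pair.

The lattice $\Lambda$ is an $\cO_K$-module of covolume $D$ and contains $x_0$. For
each $p$, the module $\Lambda\otimes\ZZ_p$ is free of rank one over
$\cO_K\otimes\ZZ_p$, and a choice of generator identifies $N$ with a unit multiple
of the norm form of that ring. Hence $N$ is a primitive integral form on
$\Lambda$, and $\|x\|\geq1$ for all non-zero $x\in\Lambda$. By Minkowski's second
theorem, a reduced basis $b_1,\dots,b_n$ of $\Lambda$ satisfies
\begin{equation}\label{eq:basis}
\|b_j\|\ll D,\qquad\Big\|\sum_jy_jb_j\Big\|\gg\max_j|y_j|\quad(y_j\in\RR).
\end{equation}
The same is true of $\cO_K$.

\begin{lemma}\label{l:prim}
Let $x_1\in x_0+Q\Lambda$. Then $m(x_1+Qy)$ is a polynomial with integer
coefficients in the coordinates of $y\in\Lambda$. Its reduction modulo any prime
$p$ is non-constant, and has degree one if $p\mid W$.
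\end{lemma}

\begin{proof}
By translation we may take $x_1=x_0$. If $p\nmid W$, the coefficients are
$p$-integral and the leading form $Q^nN(y)/W$ is non-zero modulo $p$. If
$p\mid W$, then $x_0$ generates $\Lambda\otimes\ZZ_p$, and
$$m(x_0+Qy)=m(x_0)+N(x_0)\frac{\Tr(y/x_0)}{t}+\frac Qt\,P(y)$$
for a polynomial $P$ over $\ZZ_p$. The middle term is a primitive linear form
over $\ZZ_p$ by the definition of $t$, and $p\mid Q/t$.
\end{proof}

Put
$$T=A^{1/n}\geq X^{10c},\qquad h=\frac{WX}{T^{n-1}},\qquad Z=\frac{v_0WX}{Q^nD},$$
and note that $TX^{-c}\leq h\leq T$. For an interval $J\subset(0,X]$, the region
$\Omega_J=\{x\in\cC:m(x)\in J\}$ has volume $v_0W|J|$. It is the difference of two
dilates, by factors $\asymp T$, of a fixed set with Lipschitz parametrisable
boundary. For $\eps\leq1$, the points within $O(\eps h)$ of $\partial\Omega_J$
therefore fill a volume $O(\eps hT^{n-1})=O(\eps WX)$. If $k\leq X^{2c}$, then a
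fundamental cell of $Qk\Lambda$ has diameter $O(QkD)=O(X^{-c}h)$. So any coset
$\Lambda'$ of $Qk\Lambda$ satisfies
\begin{align}
\#(\Lambda'\cap\Omega_J)&=k^{-n}Z\big(|J|/X+O(X^{-c})\big),\label{eq:count}\\
\#\{x\in\Lambda':\mathrm{dist}(x,\partial\Omega_J)\ll\eps h\}&\ll\eps k^{-n}Z,
\qquad(X^{-c}\leq\eps\leq1).\label{eq:boundary}
\end{align}

For square-free $d$ coprime to $W$, define $\rho(d)=\prod_{p\mid d}\rho(p)$, where
$$\rho(p)=1-\prod_{\fp\mid p}\Big(1-\frac1{N\fp}\Big)\leq\frac np.$$
Given an arithmetic progression $I\subset[X]$, let
$$\cX(I,d)=\{x\in\cX:m(x)\in I,\ d\mid N(x)\}.$$

\begin{lemma}[Major arc estimate]\label{l:major}
Let $I\subset[X]$ be a progression of common difference $q\leq X^c$ on which
$A+Wm$ is coprime to $q$. Let $d\leq X^c$ be square-free and coprime to $qW$. Then
$$\#\cX(I,d)=Z\rho(d)\Big(\frac{\#I}{X}+O(X^{-c})\Big)
\prod_{p\mid q,\ p\nmid W}\frac{1-\rho(p)}{1-1/p}.$$
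\end{lemma}

\begin{proof}
Write $x=x_0+Qy$ and consider the classes of $y$ modulo $qd\Lambda$. At a prime
$p\nmid W$, the norm of $x$ is a unit with probability $1-\rho(p)$. Given this, it
is uniformly distributed in $\ZZ_p^*$, since $p$ is unramified. At a prime
$p\mid W$, Lemma \ref{l:prim} and Hensel's lemma show that $m(x)$ is uniformly
distributed in $\ZZ_p$. The proportion of classes that satisfy our congruences is
thus $\rho(d)/q$ times the product in the statement. Apply \eqref{eq:count} with
$k=qd$ and with $J$ the convex hull of $I$, which has length $q(\#I-1)$.
\end{proof}

The values of $m(x)$ on a single set $\cX$ are in general very sparse in $[X]$.
The next lemma recovers all norms by averaging over the pairs $(\fb,x_0)$. Let
$\mathcal R(m)$ be the number of integral ideals of norm $A+Wm$ if
$(A+Wm)/\lambda$ is a norm from $K$, and let $\mathcal R(m)=0$ otherwise. Let
$\kappa_K$ be the residue of $\zeta_K$ at $1$.

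\begin{lemma}\label{l:average}
There are a probability measure $\mathbb P$ on the pairs $(\fb,x_0)$ and a number
$$\mathfrak S\gg\kappa_K\frac{W}{\phi(W)}\prod_{\fp\mid W}\Big(1-\frac1{N\fp}\Big)$$
such that, for all $m\in[X]$,
$$\mathcal R(m)=\frac{\mathfrak SX}{Z}\int\#\{x\in\cX:m(x)=m\}\,d\mathbb P.$$
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the group of fractional ideals coprime to $W$, and define
$$\pi:\mathcal I\to(\ZZ/W\ZZ)^*\times\QQ^*/N(K^*),\qquad\pi(\fa)=(N\fa,N\fa).$$
If $y\equiv1\pmod Q$, then $N(y)\equiv1\pmod W$, because $W=Qt$ divides $Q^2$. So
$\pi$ factors through the narrow ray class group modulo $Q$. If
$N\fa\equiv1\pmod W$, then $N\fa$ is everywhere a local norm, by (N1) and (N2).
Hence $\#\pi(\mathcal I)\ll\phi(W)$ by (N3).

The fibre $\pi^{-1}(A,\lambda)$ is not empty. Indeed, by (c) and weak
approximation there is $y\in K^*$ such that $\lambda N(y)$ is positive and lies in
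$A+W\ZZ_p$ for all $p\mid W$. This number is a local norm at all other primes, so
it is the norm of an element of $\mathcal I$.

Choose an integral ideal $\fb$ in each ray class contained in this fibre. The
integral ideals in the class of $\fb$ are the $y\fb$, where
$y\in1+Q\fb^{-1}$ is totally positive and is taken modulo the group $U$ of
totally positive units congruent to $1$ modulo $Q$. The group $U$ is a cocompact
lattice in the group $\mathcal T$ of totally positive elements of $K_\RR$ of norm
$1$. Normalise the Haar measure on $\mathcal T$ so that $\mathcal T\cap\cC$ has
measure $1$. Then $\{\tau\in\mathcal T:\tau y\in\cC\}$ has measure $1$ if $y$ is
totally positive and is empty otherwise. By unfolding, the number of integral
ideals of norm $a$ in the class of $\fb$ equals
$$\int_{\mathcal T/U}\#\{x\in(x_0+Q\Lambda)\cap\cC:N(x)=a\}\,d\tau,
\qquad x_0=\tau(N\fb)^{1/n}.$$
Summing over $\fb$ gives the required formula, with $\mathfrak SX/Z$ replaced by
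the total mass $\mathfrak M$ of the resulting measure. To evaluate
$\mathfrak M$, sum over all $a\leq Y$ and let $Y\to\infty$. Since ideals are
equidistributed among ray classes, we obtain
$$\frac{\mathfrak Mv_0}{Q^nD}=\frac{\kappa_K}{\#\pi(\mathcal I)}
\prod_{\fp\mid W}\Big(1-\frac1{N\fp}\Big).$$
Thus $\mathfrak S=\mathfrak MZ/X$ satisfies the stated bound.
\end{proof}

Finally, we need one half of Mertens' theorem, uniformly in $K$.

\begin{lemma}\label{l:mertens}
We have
$\prod_{p\leq R}\prod_{\fp\mid p}(1-1/N\fp)^{-1}\ll_\gamma\kappa_K\log R$.
\end{lemma}

\begin{proof}
We may assume that $K\neq\QQ$. Put $\mathcal L=\log D_K$. By
\cite[Lemmas 3 and 8]{Stark}, a zero of $\zeta_K$ within $1/(4\,n!\,\mathcal L)$ of $1$
is real and is a zero of the zeta function of a quadratic subfield. The theorem
of \cite{OpenAI} states that $(1-\beta)\log q$ is bounded below by an absolute
positive constant for every real zero $\beta\in(0,1)$ of the $L$-function of a
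primitive real character of conductor $q\geq3$. Hence $|1-z|\gg1/\mathcal L$ for
all zeros $z$ of $\zeta_K$.

For $1<s\leq3$, the Hadamard factorisation gives
$$\frac{\zeta_K'}{\zeta_K}(s)+\frac1{s-1}
=\sum_z\mathrm{Re}\frac1{s-z}+O(\mathcal L),$$
where $z$ runs over the non-trivial zeros. Let $1<s\leq2$ and
$s'=s+1/\mathcal L$. Since $\zeta_K'(s')<0$, the sum at $s'$ is $O(\mathcal L)$.
Since $|s'-z|\ll|s-z|$, the sum at $s$ is $O(\mathcal L)$ as well. Integrating up
to $s_1=1+1/\log R$, we find that
$$(s_1-1)\zeta_K(s_1)\leq\kappa_K\exp(O(\mathcal L/\log R))\ll_\gamma\kappa_K.$$
The product in the statement is $O(\zeta_K(s_1))$, because
$\sum_{p\leq R}(\log p)/p\ll\log R$.
\end{proof}

\section{Nilsequences along the values of a norm form}\label{s:nil}

The aim of this section is to show that an equidistributed nilsequence remains
equidistributed along the sets $\cX(I,d)$, on average over $d$. We begin with
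a statement about real polynomials. It relies on the observation that a
polynomial of bounded degree with integer coefficients that is $o(L)$ on a cube
$[0,L]^j$ must be constant. Indeed, its coefficient of $\by^{\mathbf i}$ is
$o(L^{1-|\mathbf i|})$.

By \eqref{eq:basis} we can fix $b_0\in\Lambda\cap\cC$ with $\|b_0\|\asymp D$. Given
$x_1\in\cX$, a positive integer $k$ and $0<\eps\leq1$, put
\begin{equation}\label{eq:box}
x(\by)=x_1+Qk\sum_{j=0}^ny_jb_j,\qquad
L=\Big\lfloor\frac{\eps h}{QkD}\Big\rfloor.
\end{equation}

\begin{lemma}\label{l:rigid}
Fix $\ell\geq1$. Suppose that $k\leq X^{c+o(1)}$ and $B,1/\eps\leq X^{o(1)}$. Let
$\psi$ be a real polynomial of degree at most $\ell$ such that
$$\psi(m(x(\by)))=\Psi(\by)+\Sigma(\by),$$
where $\Psi\in\ZZ[\by]$ has degree at most $n\ell$ and $|\Sigma|\leq B$ on
$[0,L]^{n+1}$. Then $\psi=\psi_1+\psi_2$ for polynomials of degree at most $\ell$
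with
$$\psi_1(m(x_1)+k^nz)\in\ZZ[z],\qquad\sup_{[0,X]}|\psi_2|\ll_\ell B\eps^{-\ell}.$$
\end{lemma}

\begin{proof}
We have $L\geq TX^{-4c}$ and therefore $DTB=o(L^2)$. On the cube $[0,L]^{n+1}$ we
have $\|x(\by)\|\ll T$ and $\partial_j\Sigma\ll B/L$.

Write $b_0=\sum_{j\geq1}a_jb_j$ with integers $a_j\ll D$. The derivation
$V_0=\partial_0-\sum_{j\geq1}a_j\partial_j$ annihilates $x(\by)$. So the integral
polynomial $V_0\Psi=-V_0\Sigma$ is $O(DB/L)=o(1)$ on the cube, and it vanishes.
Hence $\Psi(\by)=\Psi^*(x(\by))$ for a polynomial $\Psi^*$ on $K_\RR$.

Next, let $\beta\in\cO_K$ satisfy $\Tr\beta=0$ and $\|\beta\|\ll D$. Such elements
span the space of elements of trace zero, as we see by taking
$\beta=n\omega-\Tr\omega$ with $\omega$ in a reduced basis of $\cO_K$. Write
$$\beta x(\by)=\sum_{j\geq1}v_j(\by)b_j,\qquad V=\sum_{j\geq1}v_j\partial_j.$$
The $v_j$ are affine-linear with integer coefficients, and they are $O(DT)$ on
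the cube by \eqref{eq:basis}. The derivation $V$ is $Qk$ times the derivative in
the direction $\beta x$. This derivative sends $N(x)$ to $\Tr(\beta)N(x)=0$. So
the integral polynomial $V\Psi=-V\Sigma$ is $O(DTB/L)=o(L)$ on the cube, and it is
constant. The constant is zero, because $\beta x$ vanishes at $x=0$.

In the coordinates $\sigma(x)$, the derivative in the direction $\beta x$ multiplies
a monomial $\prod_\sigma\sigma(x)^{i_\sigma}$ by $\sum_\sigma i_\sigma\sigma(\beta)$. This
factor vanishes for all our $\beta$ only if all $i_\sigma$ are equal. Hence $\Psi^*$
is a polynomial in $N(x)$, that is,
$$\Psi(\by)=\psi_1(m(x(\by)))$$
with $\deg\psi_1\leq\ell$. The coefficients of $\psi_1$ are rational, since it is
integral at infinitely many integers.

Write $m(x(\by))=m(x_1)+k_0P(\by)$, where $k_0\in\ZZ$ and $P\in\ZZ[\by]$ is
primitive with $P(\mathbf0)=0$. Lemma \ref{l:prim}, applied with $y_0=0$, shows
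that $k_0\mid k^n$. The polynomial $\psi_1(m(x_1)+k_0z)$ has integer
coefficients. Otherwise, clearing denominators would produce a prime $p$ and a
non-zero polynomial over $\mathbb F_p$ that vanishes at the non-constant element
$P$ of $\mathbb F_p[\by]$. This proves the first assertion.

Finally, let $y_0$ run over $[0,L]$ and set the other variables equal to zero.
Then $x(\by)\in\cC$, and \eqref{eq:cone} gives
$\partial_0m(x(\by))\asymp QkDT^{n-1}/W$. Thus $m(x(\by))$ sweeps out an interval of
length $\asymp\eps X$ that starts in $[X]$. On this interval
$\psi_2=\psi-\psi_1$ is bounded by $B$, and the second assertion follows by
Lagrange interpolation.
\end{proof}

Recall that $(g(m)\Gamma)_{m\in[X]}$ is \emph{totally $\delta$-equidistributed} if
$|\EE_{m\in P}F(g(m)\Gamma)-\int F|\leq\delta\|F\|_{\mathrm{Lip}}$ for all Lipschitz
functions $F$ and all progressions $P\subset[X]$ of length at least $\delta X$.
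We use the quantitative Leibman theorem of Green and Tao for cubes
\cite[Theorem 8.6]{GT-poly}, \cite{GT-err}. It states that if $G/\Gamma$ has a
$1/\delta$-rational Mal'cev basis and a polynomial sequence $g$ fails to be
$\delta$-equidistributed on $[L]^j$, then there is a horizontal character $\xi$ with
$0<|\xi|\leq\delta^{-O(1)}$ and $\|\xi\circ g\|_{C^\infty[L]^j}\leq\delta^{-O(1)}$. The
exponents depend only on $j$, the dimension and the degree.

\begin{proposition}[Minor arc estimate]\label{p:minor}
There is a constant $C=C(n,m_G,\ell)$ with the following property. Fix $C_0\geq1$,
let $X$ be sufficiently large, and let $(\log X)^{-C_0}\leq\delta\leq1/\log X$. Let
$G/\Gamma$ have dimension $m_G$, a filtration of degree $\ell$ and a
$1/\delta$-rational Mal'cev basis. Suppose that $g\in\mathrm{poly}(\ZZ,G_\bullet)$ is
totally $\delta^C$-equidistributed on $[X]$, and that $F:G/\Gamma\to[-1,1]$ satisfies
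$\int F=0$ and $\|F\|_{\mathrm{Lip}}\leq1/\delta$. Then, for every progression
$I\subset[X]$ of common difference $q\leq1/\delta$,
$$\sum_{\substack{d\leq X^c\\ \gcd(d,qW)=1}}\mu^2(d)
\bigg|\sum_{x\in\cX(I,d)}F(g(m(x))\Gamma)\bigg|\leq\delta Z.$$
\end{proposition}

\begin{proof}
Suppose that the bound fails. The exponents $O(1)$ below depend only on $n$, $m_G$
and $\ell$. The set $\cX(I,d)$ is the intersection of a region $\Omega_J$ with at
most $\rho(d)(qd)^n$ cosets of $Qqd\Lambda$, and so $\#\cX(I,d)\ll\rho(d)Z$. Call $d$
\emph{exceptional} if its inner sum exceeds $\delta^{n+2}\rho(d)Z$ in absolute
value. Since $\sum_d\rho(d)\ll(\log X)^n$, the sum of $\rho(d)$ over exceptional $d$
is $\gg\delta$. Since $\sum_dd\rho(d)^2\ll(\log X)^{n^2}$, the Cauchy--Schwarz
inequality shows that the sum of their reciprocals is at least $\delta^{O(1)}$.
Hence some interval $[d_0,2d_0)$ contains at least $\delta^{O(1)}d_0$ exceptional
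values.

Let $d$ be exceptional, and take $k=qd$ and $\eps=\delta^{n+3}$ in \eqref{eq:box}.
For $\by\in[L]^{n+1}$, the vector $Qk\sum_jy_jb_j$ lies in $Qk\Lambda$ and has length
$O(\eps h)$. By \eqref{eq:boundary}, translating $x$ by this vector changes the
inner sum by $O(\eps\rho(d)Z)$. Averaging over $\by$, we find $x_1\in\cX$ such that
$$\big|\EE_{\by\in[L]^{n+1}}F(g(m(x(\by)))\Gamma)\big|\gg\delta^{n+2}.$$
As in \cite[\S4]{M}, the sequence $g(m(x(\by)))$ is polynomial for the filtration
$(G_{\lceil j/n\rceil})_j$, to which the given Mal'cev basis is also adapted. The
Leibman theorem provides a horizontal character $\xi$ with
$0<|\xi|\leq\delta^{-O(1)}$. Multiply $\xi$ by $(n\ell)!$ to clear the denominators of
binomial coefficients, and lift it to a homomorphism $G\to\RR$. Then
$\psi=\xi\circ g$ satisfies the hypothesis of Lemma \ref{l:rigid} with
$B=\delta^{-O(1)}$.

By the pigeonhole principle, the same $\xi$ occurs for at least $\delta^{O(1)}d_0$
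values of $d\in[d_0,2d_0)$. Only $O(d_0^2/Y)$ pairs in this interval have a common
divisor greater than $Y$. So there are two such values $d,d'$, possibly equal,
for which
$$e:=(q\gcd(d,d'))^n\leq\delta^{-O(1)}.$$
Lemma \ref{l:rigid} gives two decompositions $\psi=\psi_1+\psi_2=\psi_1'+\psi_2'$,
where $\psi_2$ and $\psi_2'$ are bounded by $\delta^{-O(1)}$ on $[0,X]$. The integers
$s=(qd)^n/e$ and $s'=(qd')^n/e$ are coprime and at most $X^{1/10}$. For suitable
integers $m_1,m_1'$ we have
$$e^\ell\psi_1(m_1+sz)\in\ZZ[z],\qquad e^\ell\psi_1'(m_1'+s'z)\in\ZZ[z].$$
Choose $0\leq m_2<ss'$ congruent to $m_1$ modulo $s$ and to $m_1'$ modulo $s'$.
Then $e^\ell(\psi_1-\psi_1')(m_2+ss'z)$ has integer coefficients and is bounded by
$\delta^{-O(1)}$ for $0\leq z\leq X^{1/2}$. It is therefore constant. Thus all
coefficients of $e^\ell\psi_1$, apart from the constant term, lie in
$\ZZ[1/s]\cap\ZZ[1/s']=\ZZ$.

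It follows that $e^\ell\xi(g(m))$ agrees modulo $1$, up to a constant, with
$e^\ell\psi_2(m)$. The derivative of the latter is at most $\delta^{-O(1)}/X$ on
$[0,X]$. The function $\exp(2\pi ie^\ell\xi)$ on $G/\Gamma$ has integral zero and
Lipschitz norm at most $\delta^{-O(1)}$, but its average along $g$ over some interval
of length at least $\delta^{O(1)}X$ has modulus at least $1/2$. This contradicts total
$\delta^C$-equidistribution if $C$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{t:nil}}\label{s:proof}

Let $\mathcal P$ be the product of the primes $p\leq R$ that do not divide $W$, and
put $V=\prod_{p\mid\mathcal P}(1-\rho(p))\gg(\log X)^{-n}$. We use the fundamental
lemma of the sieve \cite[Lemma 6.3]{IK} in dimension $n$. If $\gamma$ is small in
terms of $n$ and $\eta$, it gives for every $\mathcal P'\mid\mathcal P$ weights
$\omega_d^\pm\in[-1,1]$, supported on the divisors $d\leq X^c$ of $\mathcal P'$, with
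$$\sum_{d\mid a}\omega^-_d\leq\mathbf1_{\gcd(a,\mathcal P')=1}\leq\sum_{d\mid a}\omega^+_d$$
and
$$\Big|\sum_d\omega_d^\pm\rho(d)-\prod_{p\mid\mathcal P'}(1-\rho(p))\Big|
\leq\frac\eta2\prod_{p\mid\mathcal P'}(1-\rho(p)).$$
For a fixed pair $(\fb,x_0)$, define
$$w(m)=\frac{X}{ZV}\,\#\{x\in\cX:m(x)=m\}\,\mathbf1_{\gcd(A+Wm,\mathcal P)=1}.$$
Lemma \ref{l:major} with $I=[X]$ gives
\begin{equation}\label{eq:w-mean}
\big|\EE_{m\in[X]}w(m)-1\big|\leq\eta/2+o(1).
\end{equation}
We claim that, for $F$ and $g$ as in the theorem,
\begin{equation}\label{eq:w-nil}
\EE_{m\in[X]}w(m)F(g(m)\Gamma)\leq(1+\eta/2)\,\EE_{m\in[X]}F(g(m)\Gamma)+o(1).
\end{equation}

We apply the factorisation theorem \cite[Theorem 1.19]{GT-poly} in the form worked
out in \cite[\S2]{GT-mob}. For any fixed $B\geq1$ it gives a number $M$ with
$\log X\leq M\leq(\log X)^{O_B(1)}$, an integer $q\leq M$, and a partition of $[X]$
into $O(M^3)$ progressions $I$ of common difference $q$ and length $\gg X/M^3$,
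such that
\begin{equation}\label{eq:factor}
F(g(m)\Gamma)=F_I(g_I(m)\Gamma_I)+O(1/M),\qquad(m\in I).
\end{equation}
Here $G_I/\Gamma_I$ has dimension and degree at most those of $G/\Gamma$, and it has an
$M^{O(1)}$-rational Mal'cev basis. The function $F_I$ takes values in $[0,1]$ and has
Lipschitz norm $M^{O(1)}$. The polynomial sequence $g_I$ is totally
$M^{-B}$-equidistributed on $[X]$. The exponents $O(1)$ do not depend on $B$.

Put $\delta=M^{-C_1}$, where $C_1\geq n+4$ exceeds these exponents. Then choose $B$
so large that Proposition \ref{p:minor} applies to $g_I$ and $F_I-\int F_I$, and
that
\begin{equation}\label{eq:mean-I}
\int F_I=\EE_{m\in I}F(g(m)\Gamma)+O(1/M).
\end{equation}

If $A+Wm$ is not coprime to $q$ on $I$, then $w$ vanishes on $I$. Otherwise we use
the upper bound sieve with $\mathcal P'=\mathcal P/\gcd(\mathcal P,q)$. As $F_I\geq0$,
$$\frac1X\sum_{m\in I}w(m)F_I(g_I(m)\Gamma_I)\leq
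\frac1{ZV}\sum_d\omega_d^+\sum_{x\in\cX(I,d)}F_I(g_I(m(x))\Gamma_I).$$
We apply Lemma \ref{l:major} to the constant $\int F_I$ and Proposition
\ref{p:minor} to $F_I-\int F_I$. This bounds the right hand side by
$$(1+\eta/2)\frac{\#I}{X}\prod_{p\mid q,\ p\nmid W}\Big(1-\frac1p\Big)^{-1}\int F_I
+O\big(\delta(\log X)^n\big).$$
The product runs over $O(\log\log X/\log\log\log X)$ primes, each of which exceeds
$\log\log X$. So it equals $1+o(1)$. Summing over $I$ and using \eqref{eq:w-mean},
\eqref{eq:factor} and \eqref{eq:mean-I}, we obtain \eqref{eq:w-nil}.

With the notation of Lemma \ref{l:average}, we now set
$$\theta(m)=\frac{\mu^2(A+Wm)}{1+\eta/2}\int w(m)\,d\mathbb P,
\quad\text{where}\quad
\int w(m)\,d\mathbb P=\frac{\mathcal R(m)}{\mathfrak SV}\mathbf1_{\gcd(A+Wm,\mathcal P)=1}.$$
Property (1) is clear, and (4) follows from \eqref{eq:w-nil}. Since $W$ has at most
$1/\gamma$ prime factors greater than $R$, Lemmas \ref{l:average} and
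\ref{l:mertens} give
$$(\mathfrak SV)^{-1}\ll_\gamma\frac{\phi(W)}{W}\log R.$$
If $A+Wm$ is coprime to $\mathcal P$, then all its prime factors exceed $R$. In that
case $\mathcal R(m)\leq n^{2/\gamma}$, and only $d=1$ contributes to \eqref{eq:nu}.
This proves (2), and it also shows that $\int w(m)\,d\mathbb P\ll_\gamma\log X$. Among
these values of $m$, the number for which $A+Wm$ is not square-free is at most
$$\sum_{R<p\leq\sqrt{2A}}\Big(\frac X{p^2}+1\Big)=o\Big(\frac X{\log X}\Big).$$
Thus (3) follows from \eqref{eq:w-mean}. \qed

\section{Proof of Theorem \ref{t:WA}}\label{s:WA}

The auxiliary notation of Sections \ref{s:prog}--\ref{s:proof} is no longer in
force. We first check that $\nu$ is pseudorandom, then replace $\theta$ by a bounded
function, and finally count solutions. The first step is the computation of
\cite[Appendix D]{GT-lin}, which we repeat because $W$ and the coefficients are large.

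\begin{lemma}\label{l:lfc}
Fix $s,k\geq1$ and $0<\gamma\leq1/(10s)$. Let $W\leq X$ be divisible by all primes up
to $\log\log X$. Let $\psi_1,\dots,\psi_s:\ZZ^k\to\ZZ$ be affine-linear maps whose
linear parts are non-zero and pairwise non-proportional modulo every $p\nmid W$.
If $Y\geq X^{1/2}$ and $\mathfrak K\subset[-Y,Y]^k$ is convex, then
$$\sum_{\bx\in\mathfrak K\cap\ZZ^k}\prod_{j=1}^s\nu(\psi_j(\bx))=\vol(\mathfrak K)+o(Y^k)$$
as $X\to\infty$, uniformly in $W$, $Y$, $\mathfrak K$ and the $\psi_j$.
\end{lemma}

\begin{proof}
Expanding \eqref{eq:nu} produces at most $R^{2s}$ systems of congruences, each of
modulus at most $R^{2s}$. Replacing the number of solutions of each by
$\vol(\mathfrak K)$ times their density costs $O(R^{4s}(\log R)^sY^{k-1})=o(Y^k)$. Write
$e^x\chi(x)=\int\varphi(\tau)e^{-ix\tau}\,d\tau$ with $\varphi$ rapidly decreasing, and put
$z_j=(1+i\tau_j)/\log R$ and $z_j'=(1+i\tau_j')/\log R$. The main term is
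$$\vol(\mathfrak K)\Big(\frac{\phi(W)\log R}{c_\chi W}\Big)^s
\int\prod_{p\nmid W}E_p\prod_j\varphi(\tau_j)\varphi(\tau_j')\,d\tau_j\,d\tau_j',$$
where the hypothesis on the linear parts gives
$$E_p=1-\sum_j\big(p^{-1-z_j}+p^{-1-z_j'}-p^{-1-z_j-z_j'}\big)+O(p^{-2}).$$
Let $\zeta_W$ be the Riemann zeta function with its Euler factors at $p\mid W$
removed. Since $W$ is divisible by all small primes,
$$\prod_{p\nmid W}E_p=(1+o(1))\prod_j
\frac{\zeta_W(1+z_j+z_j')}{\zeta_W(1+z_j)\zeta_W(1+z_j')}.$$
This is at most $(\log R)^{O(1)}$, so we may restrict to
$|\tau_j|,|\tau_j'|\leq(\log R)^{1/2}$. In that range
$\zeta_W(1+z)=(1+o(1))\phi(W)/(Wz)$ for each argument $z$ that occurs, because
$\sum_{p\mid W}(\log p)/p\ll\log\log X$. The lemma now follows from the identity
$$\iint\frac{(1+i\tau)(1+i\tau')}{2+i\tau+i\tau'}\varphi(\tau)\varphi(\tau')\,d\tau\,d\tau'
=\int_0^\infty\chi'(x)^2\,dx=c_\chi.$$
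\end{proof}

The next proposition is proved by the duality argument of Gowers \cite{Gowers} and
of Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}. A related transference
principle from one-sided information on nilsequences appears in \cite{BST}.

\begin{proposition}\label{p:model}
Let $k\geq2$, and let $\theta$ be as in Theorem \ref{t:nil}, with
$\gamma\leq4^{-k}/10$. Then there is a function $\theta^*:[X]\to[0,1]$ with
$\|\theta-\theta^*\|_{U^k[X]}=o(1)$, uniformly in the admissible data.
\end{proposition}

\begin{proof}
We use the inverse theorem of Green, Tao and Ziegler \cite{GTZ} in the relative
form \cite[Theorem 5.1]{DK}. For every $\eps>0$ it provides $\eps'>0$ and a class
$\mathcal F=-\mathcal F$ of $[-1,1]$-valued nilsequences, on finitely many nilmanifolds
and with bounded Lipschitz norms, with the following property. Let
$\widetilde X\in[20X,40X]$ be prime, and let $\tilde\nu\geq0$ be a function on
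$\ZZ/\widetilde X\ZZ$ such that $\|\tilde\nu-1\|_{U^{2k}}$ is sufficiently small. If a real
function $f$ on $[X]$ satisfies $|f|\leq\tilde\nu$ and $\|f\|_{U^k[X]}\geq\eps$, then
$\EE f\Phi\geq\eps'$ for some $\Phi\in\mathcal F$.

Take $\tilde\nu(m)=(1+\nu(A+Wm))/2$ on $[X]$, and $\tilde\nu=1$ elsewhere. Expanding
the norm and applying Lemma \ref{l:lfc} gives $\|\tilde\nu-1\|_{U^{2k}}=o(1)$. There is
a constant $C\geq1$ such that $|\theta-\theta^*|\leq C\tilde\nu$ for every
$\theta^*:[X]\to[0,1]$.

Suppose that $\|\theta-\theta^*\|_{U^k[X]}\geq C\eps$ for all such $\theta^*$, and that $X$
is large. By the minimax theorem there is a convex combination $\Phi$ of elements of
$\mathcal F$ with $\EE(\theta-\theta^*)\Phi\geq\eps'/2$ for all $\theta^*$. Taking
$\theta^*=\mathbf1_{\Phi>0}$ and writing $\Phi_+=\max(\Phi,0)$, we obtain
$$\EE\,\theta\Phi_+\geq\EE\,\Phi_++\eps'/2.$$
Let $\Phi'$ be the mean of $J=\lceil(4/\eps')^2\rceil$ elements of $\mathcal F$, drawn
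independently according to the coefficients of $\Phi$. At every point, the
expectation of $\Phi'_+$ lies between $\Phi_+$ and $\Phi_++J^{-1/2}$. So some choice
satisfies $\EE\,\theta\Phi'_+\geq\EE\,\Phi'_++\eps'/4$. But $\Phi'_+$ is a $[0,1]$-valued
nilsequence of bounded Lipschitz norm on one of finitely many product
nilmanifolds. This contradicts Theorem \ref{t:nil}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:WA}]
Let $B=\max(\Delta,B_0)$, where the integer $B_0$ is large in terms of $r$ and $n$. All
terms $o(1)$ refer to $B\to\infty$. Let $S$ be the set of primes that divide $\Delta$ or
do not exceed $\log B$, and put
$$W_0=n^2\Delta\prod_{p\in S}p,\quad W=W_0\Delta,\quad X'=B^{170n},\quad X=rX',
\quad Y=WX',\quad T=B^{15}X.$$
Since $\prod_{p\leq\log B}p\leq4^{\log B}$, we have $W\leq B^6$. The prime factors of $W$
are exactly the elements of $S$.

Choose $\bu_1\in\ZZ^2$ as follows. For $p\mid\Delta$ we ask that
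$\bu_1\equiv\bu_0\pmod{p^{v_p(W_0)}}$. For the other $p\in S$ we ask that $p$ divides
no $f_i(\bu_1)$, which is possible because $p>r$. By adding multiples of $W_0\be_1$ and
$W_0\be_2$, we arrange that $|f_i(\bu_1-T\bu_\infty)|\leq W$ for $i=1,2$. By
\eqref{eq:cramer}, this quantity is then at most $2W\Delta$ for every $i$. For
$\bx\in[Y]^r$ put
$$\bu(\bx)=\bu_1+W_0(x_1\be_1+\dots+x_r\be_r).$$
We have
$$|f_i(\bu(\bx))-f_i(T\bu_\infty)|\leq2B^{12}X,\qquad
B^{14}X\leq|f_i(T\bu_\infty)|\leq B^{16}X.$$
So every $\bu(\bx)$ satisfies (1) and (3), and it remains to find $\bx$ for which (2)
holds.

Let $l_i=\pm\prod_{p\mid\Delta}p^{v_p(f_i(\bu_0))}$, with the sign of $f_i(\bu_\infty)$.
This is a divisor of $\Delta$. The map
$$\psi_i(\bx)=\frac{f_i(\bu(\bx))}{l_i}=\frac{f_i(\bu_1)}{l_i}+\sum_{j\neq i}c_{ij}x_j,
\qquad c_{ij}=\frac{W_0\Delta_{ij}}{l_i},$$
does not depend on $x_i$, and each $c_{ij}$ is an integer dividing $W$. Its values are
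coprime to $W$ and lie in $[B^{13}X/2,2B^{16}X]$. Put $\lambda_i'=\lambda_i/l_i$. By (N1)
and (N2), the number $\psi_i(\bx)/\lambda_i'$ is a local norm from $K_i$ at the real
place and at all $p\in S$, while $\lambda_i'$ is a local norm at all other primes.

Fix $i$. For each $j\neq i$, partition $[Y]$ into progressions of length $X'$ and
common difference $W/|c_{ij}|$. The products of these progressions partition
$[Y]^{r-1}$ into cells. Each cell has coordinates $y_j\in[X']$, for $j\neq i$, in which
$$\psi_i=A+W\sum_{j\neq i}y_j$$
for an integer $A$ depending on the cell. This integer is congruent modulo $W$ to the
values of $\psi_i$ on the cell and differs from them by at most $WX$. Since
$X^{1/(10n)}\geq B^{17}$, the tuple $(K_i,X,W,A,\lambda_i')$ is admissible.

Take $\eta=1/(2r)$, and let $\gamma\leq4^{-r}/10$ be small enough for Theorem
\ref{t:nil} in every degree dividing $n$. On each cell, that theorem and Proposition
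\ref{p:model} with $k=r-1$ give functions $\theta$ and $\theta^*$. We define, cell by
cell,
$$\Theta_i=\theta\Big(\sum_{j\neq i}y_j\Big),\qquad
\Theta_i^*=\theta^*\Big(\sum_{j\neq i}y_j\Big).$$
These are functions of $(x_j)_{j\neq i}$ with $0\leq\Theta_i\ll\nu\circ\psi_i$ and
$0\leq\Theta_i^*\leq1$. If $\beta_j$, for $j\neq i$, is a $[0,1]$-valued function of these
variables that does not depend on $x_j$, then
\begin{equation}\label{eq:cut}
\EE\,(\Theta_i-\Theta_i^*)\prod_{j\neq i}\beta_j=o(1).
\end{equation}
Indeed, on each cell we may embed $[X]$ in a cyclic group of order $O_r(X)$ and absorb
the conditions $y_j\in[X']$ into the functions $\beta_{j'}$ with $j'\neq j$. Then $r-1$
applications of the Cauchy--Schwarz inequality bound the average by
$O_r(\|\theta-\theta^*\|_{U^{r-1}[X]})$.

We next bound the mean of $\Theta_i^*$. On a cell, the sum $\sum_jy_j$ takes each value
with probability at most $1/X'=r/X$. Since $1-\theta^*$ is non-negative and has mean at
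most $\eta+o(1)$ on $[X]$, we obtain
$$\EE(1-\Theta_i^*)\leq r\eta+o(1).$$
The construction above works for any smaller fixed $\eta$, with $\gamma$ decreased
accordingly. We now use it with $\eta=1/(2r^2)$, so that
\begin{equation}\label{eq:dense}
\EE_{\bx\in[Y]^r}\prod_{i=1}^r\Theta_i^*\geq1-\sum_{i=1}^r\EE(1-\Theta_i^*)
\geq\frac12-o(1).
\end{equation}

Finally, we apply the counting lemma of Conlon, Fox and Zhao
\cite[Theorem 2.17]{CFZ}. Given \eqref{eq:cut} and the pointwise bounds on $\Theta_i$
and $\Theta_i^*$, it states that
$$\EE\prod_i\Theta_i=\EE\prod_i\Theta_i^*+o(1),$$
provided that the following linear forms condition holds. Take two independent copies
$x_j^{(0)},x_j^{(1)}\in[Y]$ of each variable. Then the product of $\nu$ over any
subfamily of the $r2^{r-1}$ forms
$$\psi_i\big((x_j^{(\omega_j)})_{j\neq i}\big),\qquad 1\leq i\leq r,\quad\omega_j\in\{0,1\},$$
must have mean $1+o(1)$. Different forms in this list involve different sets of
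variables, and their non-zero linear coefficients divide $W$. So the condition follows
from Lemma \ref{l:lfc}.

By \eqref{eq:dense}, there is $\bx$ with $\Theta_i>0$ for all $i$ once $B_0$ is large
enough. For this $\bx$, each $\psi_i(\bx)$ is square-free and each
$f_i(\bu(\bx))/\lambda_i=\psi_i(\bx)/\lambda_i'$ is a norm from $K_i$. This is (2).
\end{proof}

\end{document}
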